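\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\hess}{\operatorname{hess}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\pair}[1]{\langle#1\rangle}

\begin{document}

\title[Stable hypersurfaces of constant scalar curvature]{Stable hypersurfaces of constant scalar curvature and the Bernstein problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a stable, properly embedded hypersurface of $\R^4$ with constant non-negative scalar curvature is a cylinder over a plane curve. This settles the conjecture of Alencar, do Carmo and Elbert for properly embedded, and more generally for Alexandrov embedded, hypersurfaces, with no assumption on curvature or growth. We also solve the Bernstein problem for zero scalar curvature in $\R^4$, and for admissible graphs with $H_{n-1}=0$ in $\R^{n+1}$ for every $n$.
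\end{abstract}

\maketitle

\section{Introduction}

Bernstein's theorem asserts that planes are the only entire minimal graphs in $\R^3$. Its natural generality was found by do Carmo and Peng \cite{dCP}, Fischer-Colbrie and Schoen \cite{FCS} and Pogorelov \cite{Po}: a complete, two-sided, stable minimal surface in $\R^3$ is a plane.

Among the higher order mean curvatures of a hypersurface in $\R^{n+1}$, the one which behaves like the mean curvature of a surface is $H_{n-1}$. The first new case is that of zero scalar curvature in $\R^4$. Alencar, do Carmo and Elbert \cite{ACE} conjectured that \emph{there is no complete stable hypersurface in $\R^4$ with zero scalar curvature and nowhere vanishing Gauss-Kronecker curvature}. Do Carmo and Elbert \cite{dCE} proved this for proper immersions of finite total curvature. Alencar, Santos and Zhou \cite{ASZ} removed the properness, and also considered positive constant scalar curvature under further hypotheses. Silva Neto \cite{SN} assumed the pinching $-H_3\geq cH_1^3>0$ together with polynomial volume growth, and excluded entire graphs with the same pinching. In \cite{ACS} the integral of $H_1$ is assumed to grow polynomially and $H_3$ to stay away from zero. To our knowledge the conjecture was open even for entire graphs.

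The common difficulty is that the linearized operator $L_1$ degenerates and that the integral of its trace is not under control. The same difficulty appears in the work of Al\'ias, Impera and Rigoli \cite{AIR} on complete hypersurfaces of constant $H_k$ in warped products whose angle function does not change sign. They assume that $H_1$ is bounded and that the hypersurface lies in a slab, and they add conditions which give either the Omori-Yau maximum principle or the parabolicity of $\dive(P_{k-1}\nabla\,\cdot\,)$. Here we work in Euclidean space and \emph{prove} parabolicity. Our main results are the following.
\begin{itemize}
\item[(A)] \emph{A stable, properly embedded hypersurface of $\R^4$ with constant non-negative scalar curvature is a cylinder over a plane curve} (Theorem \ref{main}). It is enough that the hypersurface be Alexandrov embedded.
\item[(B)] \emph{An entire graph in $\R^4$ with zero scalar curvature is a cylinder over a plane curve} (Theorem \ref{bern4}). No ellipticity is assumed.
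\item[(C)] \emph{An entire graph in $\R^{n+1}$ with $H_{n-1}=0$ and $H_1,\dots,H_{n-2}\geq0$ is the product of $\R^2$ and a convex hypersurface} (Theorem \ref{bernn}).
\end{itemize}
We do not settle the conjecture for complete immersions which are not Alexandrov embedded; see Remark \ref{open}.

The proof of (A) follows Pogorelov's plan, with the high powers of the distance used as test functions by Castillon \cite{Ca}. What is needed is a replacement for the Gauss-Bonnet formula on geodesic discs. We obtain it by measuring distance in the domain bounded by the hypersurface, rather than in the hypersurface. By a theorem of Alexander, Berg and Bishop \cite{ABB} this distance is convex on the universal cover. We compare its gradient with the Gauss map by means of transgression forms in the manner of Chern \cite{Ch1}, and we control the remaining terms by a monotone quantity along the rays.

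Section 2 fixes notation and collects some elementary facts. Section 3 studies the distance function of the enclosed domain, and Section 4 contains the main integral estimate. In Section 5 we prove (A) and derive a consequence for the Gauss map. Sections 6 and 7, which are independent of Sections 3 to 5, deal with entire graphs.

\section{Preliminaries}

Let $X:\Sigma^n\to\R^{n+1}$ be a hypersurface with unit normal $\nu$. Unless otherwise stated it is smooth and connected. We set $A=d\nu$, so that a sphere has $A>0$ for the outward normal. Let $S_k=\binom nkH_k$ be the elementary symmetric functions of $A$. The scalar curvature is $2S_2$. The Newton tensors $P_0=I$, $P_k=S_kI-AP_{k-1}$ are divergence free \cite{Re}, so that $L_k=\Tr(P_k\circ\hess)=\dive(P_k\nabla\,\cdot\,)$. They satisfy $\Tr P_k=(n-k)S_k$, $\Tr(AP_k)=(k+1)S_{k+1}$ and
\[
V_k:=\Tr(A^2P_{k-1})=S_1S_k-(k+1)S_{k+1}.
\]
We call $\Sigma$ \emph{$k$-admissible} if $S_1,\dots,S_k\geq0$, that is, if $A$ lies in the closed G\aa rding cone \cite{Ga}. In this case $P_0,\dots,P_{k-1}\geq0$, and hence $V_k\geq0$. The condition is preserved when a positive semi-definite tensor is added to $A$.

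Let $T$ be the last vector of the standard basis, $h=\pair{X,T}$ the height function and $\Theta=-\pair{\nu,T}$ the angle function. Then $|\nabla h|^2=1-\Theta^2$, $\hess h=\Theta A$ and $\nabla\Theta=-A\nabla h$. With $P_{-1}=0$ this gives
\begin{equation}\label{height}
L_jh=(j+1)S_{j+1}\Theta,\qquad P_j\nabla h=S_j\nabla h+P_{j-1}\nabla\Theta .
\end{equation}
If $S_k$ is constant, the divergence of the second identity with $j=k$ is
\begin{equation}\label{jacobi}
L_{k-1}\Theta+V_k\Theta=0 .
\end{equation}

\begin{definition}
An oriented hypersurface with constant $H_k$ is \emph{stable} if
\begin{equation}\label{stab}
\int_\Sigma V_k\varphi^2\leq\int_\Sigma\pair{P_{k-1}\nabla\varphi,\nabla\varphi}
\end{equation}
for every compactly supported Lipschitz function $\varphi$.
\end{definition}

Rapidly oscillating test functions show that \eqref{stab} forces $P_{k-1}\geq0$. In particular, a stable hypersurface with constant $H_2\geq0$ is $2$-admissible. The hypersurfaces in the conjecture of \cite{ACE} satisfy \eqref{stab} for the orientation with $H_1>0$.

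\begin{lemma}\label{basic}
Let $\Sigma$ be $k$-admissible with constant $H_k$.
\begin{itemize}
\item[(i)] If $\Theta$ never vanishes, then $\Sigma$ is stable.
\item[(ii)] If $\Sigma$ is stable, so is every covering of $\Sigma$.
\item[(iii)] If $\Sigma$ is stable and there is a proper Lipschitz function $r\geq0$ on $\Sigma$ with $\int_{\{r\leq R\}}\pair{P_{k-1}\nabla r,\nabla r}=O(R^2)$, then $V_k\equiv0$.
\end{itemize}
\end{lemma}

\begin{proof}
If $P\geq0$, $v>0$ and $\dive(P\nabla v)+V_kv\leq0$, multiplication by $\varphi^2/v$ and the Cauchy-Schwarz inequality give $\int V_k\varphi^2\leq\int\pair{P\nabla\varphi,\nabla\varphi}$. By \eqref{jacobi} this proves (i).

For (ii), note that \eqref{stab} also holds with $P=P_{k-1}+\varepsilon I$, which is positive definite. Hence a function $v$ as above exists. It is a first eigenfunction if $\Sigma$ is compact, and otherwise it is given by the exhaustion argument of \cite[Theorem 1]{FCS}. Lift $v$ to the covering and let $\varepsilon\to0$.

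For (iii), let $\varphi$ equal $1$ for $r\leq R$, $2-\log r/\log R$ for $R\leq r\leq R^2$, and $0$ for $r\geq R^2$. Summing over dyadic annuli, the right side of \eqref{stab} is $O(1/\log R)$.
\end{proof}

In dimension $n=3$ we write $V=V_2$. On a $2$-admissible hypersurface
\begin{equation}\label{VS3}
V\geq\max\{0,-3S_3\}.
\end{equation}

\begin{lemma}\label{algebra}
Let $\Sigma^3$ be $2$-admissible and let $e$ be a unit tangent vector. Put $A_0=\pair{Ae,e}$ and let $A'$ be the restriction of the second fundamental form to $e^\perp$, so that $\Tr A'=\pair{P_1e,e}\geq0$.
\begin{itemize}
\item[(i)] If $A_0\leq0$, then $\det A'\geq4A_0^2$ and $\Tr A'\geq4|A_0|$.
\item[(ii)] If $\det A'<0$, then $(\det A')^2\leq\frac13V\Tr A'$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $e_1,e_2$ diagonalize $A'$, with eigenvalues $\alpha_1,\alpha_2$, and let $y_i=\pair{Ae,e_i}$. Then
\[
S_2=A_0\Tr A'+\det A'-|y|^2,\qquad S_3=A_0\det A'-\alpha_2y_1^2-\alpha_1y_2^2 .
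\]
If $A_0\leq0$, the first formula gives $\frac14(\Tr A')^2\geq\det A'\geq|A_0|\Tr A'$. This proves (i) when $\Tr A'>0$. When $\Tr A'=0$ we have $A_0=0$, because $S_1\geq0$. The two formulas together give
\[
-S_3\Tr A'=(\det A')^2-S_2\det A'+\alpha_2^2y_1^2+\alpha_1^2y_2^2,
\]
and (ii) follows from \eqref{VS3}.
\end{proof}

\begin{definition}
An oriented hypersurface $X:\Sigma\to\R^{n+1}$ is \emph{Alexandrov embedded} if $\Sigma$ is the boundary of a connected, metrically complete, flat manifold $\Omega^{n+1}$, the map $X$ extends to an isometric immersion of $\Omega$, and $\nu$ is the outward normal.
\end{definition}

Such a hypersurface is complete, but it need not be proper. A properly embedded hypersurface separates $\R^{n+1}$, so it is Alexandrov embedded for both orientations.

\section{The distance function of the enclosed domain}

In this section and the next, $\Omega^4$ is a complete, simply connected, flat manifold, isometrically immersed in $\R^4$. Its boundary $\Sigma$, not necessarily connected, is assumed to be $2$-admissible for the outward normal. We identify the tangent spaces of $\Omega$ with $\R^4$. Fix an interior point $o$, let $r$ be the distance from $o$ in the length metric of $\Omega$, and let $\Omega^*=\Omega\setminus(\Sigma\cup\{o\})$. The function $r$ is proper. Fix $R>0$ and put
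\begin{equation}\label{F}
F(r)=(1-r/R)_+^{1000}.
\end{equation}
Then $F,F''\geq0$ and $F',F'''\leq0$. Moreover
\begin{equation}\label{Fder}
(F')^2=\tfrac{1000}{999}FF'',\qquad (F'')^2=\tfrac{999}{998}F'F''' .
\end{equation}
For small $\delta>0$, the set $\Sigma_\delta$ of points at distance $\delta$ from $\Sigma$ is a smooth hypersurface near the compact set $\{r\leq R\}$. Its second fundamental form is $A(I-\delta A)^{-1}\geq A$, so it is $2$-admissible. We again call $\nu$ its outward normal.

We use two known facts about Riemannian manifolds with smooth boundary. First, shortest paths are of class $C^1$ \cite{AA}. Second, such a manifold has curvature $\leq0$ in the sense of Alexandrov provided that its interior sectional curvatures are $\leq0$, and that the same holds for the sectional curvatures of the boundary on those $2$-planes all of whose normal curvature vectors point outward \cite{ABB}.

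\begin{lemma}\label{dist}
On $\Omega^*$ the function $r$ is locally convex and of class $C^{1,1}_{\rm loc}$. Its gradient $Z$ is a unit field whose integral curves are straight. For every $\eta>0$ we have $\pair{Z,\nu}\geq-\eta$ on $\Sigma_\delta\cap\{r\leq R\}$ if $\delta$ is small enough.
\end{lemma}

\begin{proof}
The normal curvature vector of $\Sigma$ in a direction $v$ is $-\pair{Av,v}\nu$. Since $P_1\geq0$, the trace of $A$ on every $2$-plane is non-negative. So the condition on the boundary in \cite{ABB} holds trivially. By the Cartan-Hadamard theorem \cite[II.4.1]{BH}, $\Omega$ is a CAT(0) space. Hence $r$ is convex along every straight segment in the interior.

Let $x$ be at distance more than $2\varepsilon$ from $\Sigma\cup\{o\}$. The shortest path from $o$ to $x$ ends with a straight segment $[x',x]$ of length $\varepsilon$, and $r\leq r(x')+|\cdot-x'|$ near $x$, with equality at $x$. A convex function with such upper supports is of class $C^{1,1}_{\rm loc}$, and its gradient is the direction of the segment.

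Finally, suppose that $x\in\Sigma_\delta\cap\{r\leq R\}$ and $\pair{Z,\nu}<-\eta$ at $x$. If $\delta$ is small in terms of $\eta$ and $R$, the segment issuing from $x$ in the direction $-Z$ meets $\Sigma$ transversally within distance $2\delta/\eta$. This segment is the last part of the shortest path from $o$ to $x$. That path is $C^1$ and stays in $\Omega$, so it cannot meet $\Sigma$ transversally.
\end{proof}

Let $B=dZ\geq0$, which is defined almost everywhere and satisfies $BZ=0$. Let $0\leq\lambda_1\leq\lambda_2\leq\lambda_3$ be its eigenvalues on $Z^\perp$, and set
\begin{equation}\label{Psi}
\Psi=F\lambda_1\lambda_2\lambda_3+\tfrac12|F'|(\lambda_1+\lambda_2)\lambda_3+\tfrac12F''\lambda_3 .
\end{equation}

\begin{lemma}\label{rays}
For almost every small $\delta$ we have $\int_{\Sigma_\delta}\Psi\pair{Z,\nu}\leq2\pi^2$.
\end{lemma}

\begin{proof}
On a compact subset of $\Omega^*$ and for small $\varepsilon$, the map $\Phi_\varepsilon(x)=x+\varepsilon Z(x)$ is bi-Lipschitz, with Jacobian $J=\prod(1+\varepsilon\lambda_i)$. Since $Z\circ\Phi_\varepsilon=Z$, we have $\lambda_i\circ\Phi_\varepsilon=\lambda_i/(1+\varepsilon\lambda_i)$ almost everywhere. The order of the eigenvalues is preserved, so
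\begin{align*}
(\Psi\circ\Phi_\varepsilon)J={}&F(r+\varepsilon)\lambda_1\lambda_2\lambda_3-\tfrac12F'(r+\varepsilon)(\lambda_1+\lambda_2+2\varepsilon\lambda_1\lambda_2)\lambda_3\\
&+\tfrac12F''(r+\varepsilon)(1+\varepsilon\lambda_1)(1+\varepsilon\lambda_2)\lambda_3 .
\end{align*}
The derivative of the right side at $\varepsilon=0$ is $\frac12F'''\lambda_3\leq0$. For a test function $\chi$, differentiate the identity $\int\chi\Psi=\int(\chi\circ\Phi_\varepsilon)(\Psi\circ\Phi_\varepsilon)J$. We find that $\dive(\Psi Z)\leq0$ on $\Omega^*$ in the sense of distributions.

Now $\Psi$ vanishes for $r\geq R$. Hence, for almost every $\delta$, the flux of $\Psi Z$ through $\Sigma_\delta$ is at most its flux through a small sphere about $o$. Near $o$ we have $\lambda_i=1/r$, and the latter flux tends to $F(0)\operatorname{vol}(\mathbb S^3)=2\pi^2$.
\end{proof}

\section{A curvature estimate for hypersurfaces with non-negative scalar curvature}

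The next theorem takes the place of the Gauss-Bonnet formula. The scalar curvature need not be constant.

\begin{theorem}\label{key}
Let $\Omega$, $\Sigma$ and $r$ be as in Section 3. For $R>0$ let $\varphi=(1-r/R)_+^{500}$. Then
\begin{equation}\label{keyineq}
\frac{14}{25}\int_\Sigma\pair{P_1\nabla\varphi,\nabla\varphi}\leq\frac59\int_\Sigma V\varphi^2+2\pi^2 .
\end{equation}
\end{theorem}

All that matters about the constants is that $14/25>5/9$. We shall apply Stokes' theorem on $\Sigma_\delta$ to a $2$-form whose coefficients depend on the angle $t$ between $\nu$ and $Z$. We introduce these coefficients first. Put
\[
u=\cos t,\qquad s=\sin t,\qquad\theta=t/s,\qquad c=0.398,\qquad\phi=\theta/2-c .
\]
Let $g(t)$ be the Lipschitz function with
\[
g=0.9\,s^3\phi+0.015\,s\quad\text{for }0\leq t\leq\pi/2,\qquad g'=\tfrac12\quad\text{for }t\geq\pi/2 .
\]
At $t=\pi/2$, $g'$ denotes the right derivative. Finally let
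\begin{align*}
\psi&=s^2\phi-g/s,& \mu_1&=2c-\tfrac12-u(c-\phi),\\
w&=(1-2c)s^2-u\psi,& \mu_2&=s^2\phi+u^2(c-\phi)-(4c-\tfrac32)u,
\end{align*}
and $\psi_-=\max\{-\psi,0\}$.

\begin{lemma}\label{numbers}
There is $t_0\in(\pi/2,\pi)$ such that the following hold for $0<t\leq t_0$.
\begin{itemize}
\item[(a)] $\mu_1\geq0$ and $\mu_2\geq0$.
\item[(b)] $\theta<4c$ and $u\leq(4c-\theta)(1+2u^2)$.
\item[(c)] $g'\geq0$. If $u>0$, then $g'+2\psi_-/u\leq\frac12$. If $u\leq0$, then $\psi\geq|u|/2$.
\item[(d)] $w\geq0.141\,s^2+0.06\,s^4$.
\item[(e)] $g'\leq4(w-0.141\,s^2)+0.3\,s^2$ and $g\geq0.015\,s$.
\end{itemize}
\end{lemma}

\begin{proof}
At $t=\pi/2$ we have $0.387<\phi<0.388$, $\psi>0.023$, $w=0.204$ and $g'=\frac12$. All the relevant inequalities are strict there, so they persist slightly beyond $\pi/2$. Let now $u>0$. Then $\psi=0.1\,s^2\phi-0.015$. From $\theta=\int_0^{\pi/2}(1+u\cos\alpha)^{-1}d\alpha$ and Jensen's inequality for the measure $\cos\alpha\,d\alpha$ we get
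\begin{equation}\label{theta}
u\geq\frac\pi2-\theta=u\int_0^{\pi/2}\frac{\cos\alpha\,d\alpha}{1+u\cos\alpha}\geq\frac u{1+\pi u/4}\geq0.56\,u .
\end{equation}
Since also $\theta\geq1$,
\[
\max\{0.102,\ 0.387-u/2\}\leq\phi\leq0.388-0.28\,u .
\]

(a) We have $c-\phi\leq0.296=2c-\frac12$. Both $\phi$ and $c-\phi$ are at least $0.092\,u=(4c-\frac32)u$.

(b) This follows from \eqref{theta} and
\[
\frac u{1+2u^2}-\frac u{1+\pi u/4}\leq u^2\Big(\frac\pi4-2u\Big)_+\leq\Big(\frac\pi{12}\Big)^3<0.018<4c-\frac\pi2 .
\]

(c) We have
\[
g'=0.9\,s^2\big(\tfrac12+u(2\phi-c)\big)+0.015\,u,
\]
and $-0.194\leq u(2\phi-c)\leq u(0.378-0.56\,u)\leq0.064$. So $g'\geq0$. If $u\leq0.4$, then $s^2\phi\geq0.84\cdot0.187>0.15$, so that $\psi_-=0$, while
\[
g'\leq0.9\,(0.5+0.378\,u-1.06\,u^2)+0.006<0.49 .
\]
If $u\geq0.4$, then $g'\leq0.9\cdot0.84\cdot0.564+0.015<0.442$. Also $\psi_-\leq0.0048+0.0102\,u^2$, so that $2\psi_-/u<0.045$.

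(d) Since $\psi\leq0.024\,s^2$,
\[
w/s^2-0.06\,s^2\geq0.144-0.024\,u+0.06\,u^2\geq0.1416 .
\]

(e) The bound on $g$ is clear. Moreover
\[
g'-4(w-0.141\,s^2)=s^2\big(0.198+u(2.2\,\phi-0.9\,c)\big)-0.045\,u,
\]
and $u(2.2\,\phi-0.9\,c)\leq u(0.496-0.616\,u)\leq0.1$.
\end{proof}

Fix a small $\delta$ for which Lemma \ref{rays} holds, $Z$ is differentiable at almost every point of $\Sigma_\delta$, and $t\leq t_0$ on $\Sigma_\delta\cap\{r\leq R\}$. By Lemma \ref{dist} and Fubini's theorem, almost every small $\delta$ will do. Until the last paragraph of this section, $A$, $P_1$, $S_k$, $V$ and $\nabla$ refer to $\Sigma_\delta$.

Where $s>0$, write $Z=u\nu+se$ and $m=-s\nu+ue$. Complete $(\nu,e)$ to a positive orthonormal frame $(\nu,e,e_1,e_2)$. We orient $\Sigma_\delta$ by $(e,e_1,e_2)$ and identify $3$-forms with functions. Define $1$-forms $\xi,\omega,\beta$ and $\R^2$-valued $1$-forms $x,a,b$ by
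\[
dX=\xi e+\sum x^ie_i,\qquad d\nu=\omega e+\sum a^ie_i,\qquad dZ=\beta m+\sum b^ie_i .
\]
Then $dr=s\xi$ and $dt=\beta-\omega$. For $\R^2$-valued $1$-forms we use the symmetric product $[a,b]=a^1\wedge b^2-a^2\wedge b^1$. Set
\begin{align*}
\tau_3&=\tfrac p2\big([a,a]+[b,b]\big)+q\,[a,b],&&p=\frac{\theta-u}{2s},\quad q=\frac{1-u\theta}{2s},\\
\tau_2&=g_1[x,a]+g_2[x,b],&&g_1=s(1-2c-u\phi),\quad g_2=s\phi,\\
\tau_1&=\tfrac g2[x,x].
\end{align*}
These forms extend across $\{s=0\}$. Indeed $s[a,b]=\det(\nu,Z,d\nu,dZ)$, and similarly for the other products, while $p/s$, $q/s$, $g_1/s$, $g_2/s$ and $g/s$ are smooth functions of $u$ near $u=1$.

Let $A_0$ and $A'$ be as in Lemma \ref{algebra}. Put $B_0=\pair{Bm,m}$ and let $B'$ be the restriction of $B$ to the span of $e_1,e_2$. Let $D=\det B'$, and let $E$ be the sum of the other two principal $2\times2$ minors of $B$ in the basis $(m,e_1,e_2)$. Thus
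\begin{equation}\label{minors}
D+E=\lambda_1\lambda_2+(\lambda_1+\lambda_2)\lambda_3,\qquad D\geq\lambda_1\lambda_2,\qquad E\geq2\lambda_1\lambda_2 .
\end{equation}
Finally let $Q\geq0$ be the trace of the product of $P_1$ with the restriction of $B$ to $T\Sigma_\delta$.

\begin{lemma}\label{forms}
The distributional differentials $d\tau_i$ are locally bounded. Almost everywhere on $\{s>0\}$ we have $dr\wedge\tau_1=sg$ and
\begin{align}
d\tau_3&=u\lambda_1\lambda_2\lambda_3-S_3,\label{t3}\\
d\tau_2-dr\wedge\tau_3&=\tfrac u2(D+E)-\tfrac12(4c-\theta)(D+u^2E)\label{t2}\\
&\qquad-\mu_1Q-\mu_2S_2-cs^2\det A',\notag\\
d\tau_1-dr\wedge\tau_2&=g'uB_0-\psi\Tr B'-w\Tr A'-g'A_0 .\label{t1}
\end{align}
\end{lemma}

\begin{proof}
Suppose first that $Z$ is an arbitrary smooth unit field along $\Sigma_\delta$. The components of $de$ and $dm$ along $e_1,e_2$ are
\[
\epsilon=(b-ua)/s,\qquad\epsilon^*=(ub-a)/s .
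\]
Since $dX$, $d\nu$ and $dZ$ are closed, the covariant exterior derivatives of $x$, $a$, $b$ are $\xi\wedge\epsilon$, $\omega\wedge\epsilon$, $\beta\wedge\epsilon^*$. Omitting the wedge sign, we get
\begin{align*}
d[x,x]&=2\xi[x,\epsilon],&d[x,a]&=\xi[a,\epsilon]+\omega[x,\epsilon],\\
d[a,a]&=2\omega[a,\epsilon],&d[x,b]&=\xi[b,\epsilon]+\beta[x,\epsilon^*],\\
d[b,b]&=2\beta[b,\epsilon^*],&d[a,b]&=\omega[b,\epsilon]+\beta[a,\epsilon^*].
\end{align*}
Using $p'=2q/s=1-2up/s$ and $q'=(p-uq)/s$, it follows that
\begin{align*}
d\tau_3={}&\tfrac12\beta[b,b]-\tfrac12\omega[a,a],\\
d\tau_2={}&s^{-1}\xi\big(-ug_1[a,a]+(g_1-ug_2)[a,b]+g_2[b,b]\big)\\
&-(g_1'+ug_1/s)\,\omega[x,a]+(g_1'-g_2/s)\,\beta[x,a]\\
&+(g_1/s-g_2')\,\omega[x,b]+(g_2'+ug_2/s)\,\beta[x,b],\\
d\tau_1={}&\tfrac12g'(\beta-\omega)[x,x]+(g/s)\,\xi\big([x,b]-u[x,a]\big).
\end{align*}
Only first derivatives of $Z$ occur, also near $\{s=0\}$. Our Lipschitz field $Z$ is a uniform limit of smooth unit fields whose differentials converge boundedly almost everywhere. So the first two formulas hold for it in the sense of distributions. So does the third, because $\tau_1$ is a Lipschitz form. The corner of $g$ causes no ambiguity, since $dt=0$ almost everywhere on $\{t=\pi/2\}$.

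Let $y_i=\pair{Ae,e_i}$ and $z_i=\pair{Bm,e_i}$. Since $e=sZ+um$ and $BZ=0$,
\[
\omega=A_0\xi+\pair{y,x},\quad a=y\xi+A'x,\quad\beta=uB_0\xi+\pair{z,x},\quad b=uz\xi+B'x .
\]
Hence $\frac12\omega[a,a]=S_3$ and $\frac12\beta[b,b]=u\lambda_1\lambda_2\lambda_3$, which is \eqref{t3}. Next, $\frac12\xi[x,x]=1$, $\frac12(\beta-\omega)[x,x]=uB_0-A_0$, $\xi[x,a]=\Tr A'$ and $\xi[x,b]=\Tr B'$. These give \eqref{t1} and $dr\wedge\tau_1=sg$. Furthermore,
\[
\tfrac12\xi[a,a]=\det A',\quad\omega[x,a]=S_2-\det A',\quad\tfrac12\xi[b,b]=D,\quad\beta[x,b]=uE,
\]
and
\begin{align*}
\xi[a,b]+u\beta[x,a]+\omega[x,b]={}&\Tr A'\Tr B'-\Tr(A'B')+u^2B_0\Tr A'\\
&+A_0\Tr B'-2u\pair{y,z}=Q .
\end{align*}
We have $g_2'=\frac12-cu$ and $g_1'=\phi-u\mu_1$. Therefore in $d\tau_2-s\xi\wedge\tau_3$ the coefficients of $\xi[a,b]$, $\beta[x,a]$ and $\omega[x,b]$ are $-\mu_1$, $-u\mu_1$ and $-\mu_1$. These terms add up to $-\mu_1Q$; this is the reason for the choice of $g_1$ and $g_2$. The coefficients of $S_2$, $\det A'$, $D$ and $E$ are, respectively,
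\begin{align*}
-g_1'-ug_1/s&=-\mu_2,& g_1'-ug_1/s-sp&=-cs^2,\\
2\phi-sp&=\tfrac u2-\tfrac12(4c-\theta),& u(g_2'+u\phi)&=\tfrac u2-\tfrac{u^2}2(4c-\theta).
\end{align*}
This proves \eqref{t2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
The form $\tau=F\tau_3-F'\tau_2+F''\tau_1$ has compact support in $\Sigma_\delta$, and
\[
d\tau=F\,d\tau_3+|F'|(d\tau_2-dr\wedge\tau_3)+F''(d\tau_1-dr\wedge\tau_2)-|F'''|\,dr\wedge\tau_1 .
\]
We first estimate the terms which contain only $B$. By \eqref{minors} and Lemma \ref{numbers}(b),
\[
\tfrac u2(D+E)-\tfrac12(4c-\theta)(D+u^2E)\leq\tfrac u2(\lambda_1+\lambda_2)\lambda_3 .
\]
By Lemma \ref{numbers}(c),
\[
g'uB_0-\psi\Tr B'\leq\tfrac u2\lambda_3 .
\]
For $u>0$ this uses $0\leq B_0\leq\lambda_3$ and $0\leq\Tr B'\leq2\lambda_3$. For $u\leq0$ it uses $g'=\frac12$ and $\lambda_3\leq B_0+\Tr B'$. We drop $-\mu_1Q$ and $-\mu_2S_2$ by (a). With \eqref{VS3} and \eqref{Psi} we obtain
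\[
d\tau\leq u\Psi+\tfrac13FV-M,
\]
where
\[
M=c|F'|s^2\det A'+F''(w\Tr A'+g'A_0)+|F'''|sg .
\]
We claim that
\begin{equation}\label{claim}
M\geq0.141\,F''s^2\Tr A'-\tfrac29FV .
\end{equation}
If $A_0\leq0$, Lemma \ref{algebra}(i) and Lemma \ref{numbers}(d),(e) give
\[
M-0.141\,F''s^2\Tr A'\geq s^2\big(4c|F'|A_0^2-0.3\,F''|A_0|+0.015\,|F'''|\big).
\]
The right side is non-negative by \eqref{Fder}, because $0.09\cdot\frac{999}{998}<0.095<16c\cdot0.015$. If $A_0>0$, we drop the terms containing $g'$ and $g$. By Lemma \ref{algebra}(ii), where $F>0$,
\begin{align*}
-c|F'|s^2\det A'&\leq c|F'|s^2\big(\tfrac13V\Tr A'\big)^{1/2}\\
&\leq\tfrac29FV+\tfrac38c^2\frac{(F')^2}Fs^4\Tr A'\leq\tfrac29FV+0.06\,F''s^4\Tr A' ,
\end{align*}
and \eqref{claim} follows from (d).

Since $s^2\Tr A'=\pair{P_1\nabla r,\nabla r}$, we have shown that almost everywhere on $\{s>0\}$
\[
d\tau\leq u\Psi+\tfrac59FV-0.141\,F''\pair{P_1\nabla r,\nabla r}.
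\]
This is a pointwise inequality between functions of $(r,\nu,Z,A,B)$ which are continuous near $Z=\nu$. Rotating $Z$ and $B$ slightly, we see that it also holds where $s=0$. Now $\int d\tau=0$. Also $\varphi^2=F$, so that $0.141\,F''\geq\frac{14}{25}\varphi'(r)^2$ by \eqref{Fder}. Thus Lemma \ref{rays} gives \eqref{keyineq} on $\Sigma_\delta$.

Finally, identify $\Sigma_\delta$ with $\Sigma$ along the normals and let $\delta\to0$. The metrics, the tensors $P_1\geq0$ and the functions $V$ and $\varphi$ converge uniformly, and the gradients of $\varphi$ stay bounded. The right side of \eqref{keyineq} converges, and the left side is lower semicontinuous under weak convergence of the gradients. This proves the theorem.
\end{proof}

\section{Stable hypersurfaces with constant 2-mean curvature}

We can now prove our first main result.

\begin{theorem}\label{main}
Let $X:\Sigma^3\to\R^4$ be a stable hypersurface with constant $H_2\geq0$. Assume that it is properly embedded or, more generally, Alexandrov embedded. Then $H_2=0$ and $X(\Sigma)$ is a cylinder $\gamma\times\R^2$ over a plane curve $\gamma$.
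\end{theorem}

\begin{proof}
By stability $\Sigma$ is $2$-admissible. Let $\Omega$ be the universal cover of the manifold bounded by $\Sigma$. Each component of $\partial\Omega$ covers $\Sigma$, so it is stable by Lemma \ref{basic}(ii). Insert \eqref{stab} in \eqref{keyineq}. Since $\frac{14}{25}-\frac59=\frac1{225}$, we get
\[
\int_{\partial\Omega}\pair{P_1\nabla\varphi,\nabla\varphi}\leq450\,\pi^2
\]
for every $R$. On $\{r\leq R/2\}$ the quantity $R|\varphi'(r)|$ is bounded below by a positive absolute constant. Hence
\[
\int_{\partial\Omega\cap\{r\leq R/2\}}\pair{P_1\nabla r,\nabla r}\leq CR^2 .
\]
By Lemma \ref{basic}(iii), $V=\Tr(A^2P_1)$ vanishes. As $P_1\geq0$ commutes with $A$, the Ricci tensor $AP_1$ vanishes, and so $\Sigma^3$ is flat. A complete flat hypersurface is a cylinder over a plane curve by the theorem of Hartman and Nirenberg \cite{HN}.
\end{proof}

Conversely, the cylinder over a complete convex curve has $V=0$ and $P_1\geq0$, so it is stable. Since cylinders have $H_3=0$, we obtain the embedded case of the conjecture of \cite{ACE}.

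\begin{corollary}
There is no stable Alexandrov embedded hypersurface in $\R^4$ with zero scalar curvature whose Gauss-Kronecker curvature is non-zero at some point. There is none with positive constant scalar curvature.
\end{corollary}

The next consequence is an analogue of the theorem of Hoffman, Osserman and Schoen \cite{HOS} on surfaces of constant mean curvature. Recall that $P_1$ is definite when $H_2>0$, and also when $H_2=0$ and $H_3\neq0$.

\begin{corollary}
Let $\Sigma^3\subset\R^4$ be properly embedded with constant $H_2\geq0$, and assume that $P_1$ is definite. If the angle function does not change sign, then $\Sigma$ is a round cylinder $\mathbb S^2\times\R$.
\end{corollary}

\begin{proof}
Orient $\Sigma$ so that $P_1>0$. By \eqref{jacobi} and the strong maximum principle, either $\Theta$ never vanishes or $\Theta\equiv0$. In the first case $\Sigma$ is stable by Lemma \ref{basic}(i). It is then a cylinder over a curve, which contradicts $P_1>0$. In the second case $\Sigma=\Sigma'\times\R$, where $\Sigma'\subset\R^3$ is complete with constant Gauss curvature $S_2$. This constant is positive because $P_1>0$. By Liebmann's theorem $\Sigma'$ is a round sphere.
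\end{proof}

\begin{remark}\label{open}
Embeddedness is used only to produce $\Omega$. A closed hypersurface of $\R^4$ with $P_1>0$ always bounds an immersed domain, by the work of Huisken and Sinestrari \cite{HS}. This was recently applied to constant scalar curvature by Li \cite{Li}; see also \cite{YZ}. We do not know whether every complete hypersurface of $\R^4$ with $P_1>0$ has an Alexandrov embedded covering. If so, Theorem \ref{main} would give the conjecture of \cite{ACE} in full.
\end{remark}

\section{Entire graphs with constant higher order mean curvature}

For graphs the growth estimate can be proved directly, in every dimension and for every order. Let $\Sigma$ be the graph of $v:\R^n\to\R$ with the downward normal. Then $\Theta>0$, and $\Theta$ times the volume element is the Lebesgue measure of $\R^n$. Let $\mathbb B_R$ be the ball of radius $R$ about the origin of $\R^{n+1}$.

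\begin{prop}\label{growth}
Let $v\in C^{2,1}_{\rm loc}(\R^n)$ have $k$-admissible graph. There is $C=C(n)$ such that for all $R>0$
\begin{align}
I_j(R):=\int_{\Sigma\cap\{|x|\leq R\}}\Theta S_j&\leq CR^{n-j},&&0\leq j\leq k,\label{Ij}\\
\int_{\Sigma\cap\mathbb B_R}S_j&\leq CR^{n-j},&&0\leq j\leq k-1.\label{Sj}
\end{align}
\end{prop}

Bounds of the type \eqref{Ij} are familiar from the theory of Hessian and curvature measures \cite{TW,DWZ}. The point of \eqref{Sj} is that the weight $\Theta$ is absent.

\begin{proof}
The tensors $P_j$ are locally Lipschitz, and the identities of Section 2 hold almost everywhere. Let $\chi=\chi(x)\geq0$ equal $1$ for $|x|\leq R$ and $0$ for $|x|\geq2R$, with $R|D\chi|+R^2|D^2\chi|\leq C$. It has compact support on $\Sigma$. With $\chi_\nu=\pair{D\chi,\nu}$ we have
\[
\pair{\nabla h,\nabla\chi}=\Theta\chi_\nu,\qquad\hess\chi=D^2\chi|_{T\Sigma}-\chi_\nu A .
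\]
Let $\zeta=\zeta(h)$ satisfy $0\leq\zeta\leq1$ and $0\leq\zeta'\leq1/R$, and let $0\leq j\leq k-1$. The second identity in \eqref{height} and an integration by parts give
\begin{multline*}
\int\zeta\pair{P_j\nabla h,\nabla\chi}\\
=\int\Theta\Big((j+1)\zeta S_j\chi_\nu-\zeta\Tr(P_{j-1}D^2\chi)-\zeta'\pair{P_{j-1}\nabla h,\nabla\chi}\Big).
\end{multline*}
Now integrate $\dive(\chi\zeta P_j\nabla h)$ and use $0\leq P_{j-1}\leq nS_{j-1}I$. With $I_{-1}=0$ we get
\begin{equation}\label{rec}
\int\chi\Big(\zeta'\pair{P_j\nabla h,\nabla h}+(j+1)\zeta\Theta S_{j+1}\Big)\leq\frac CRI_j(2R)+\frac C{R^2}I_{j-1}(2R).
\end{equation}
Since $I_0(R)=CR^n$, the choice $\zeta=1$ proves \eqref{Ij} by induction.

Next choose $\zeta$ with $\zeta'\geq1/(4R)$ on $[-R,R]$. Then \eqref{rec} and \eqref{Ij} give
\[
\int_{\Sigma\cap\mathbb B_R}\pair{P_j\nabla h,\nabla h}\leq CR^{n-j}.
\]
Let $0\leq\eta\leq1$ be supported in $\mathbb B_{2R}$ and equal to $1$ on $\mathbb B_R$, with $|\nabla\eta|\leq C/R$. By \eqref{height} again,
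\[
\int\eta S_j|\nabla h|^2=\int\eta\pair{P_j\nabla h,\nabla h}+\int\Theta\pair{P_{j-1}\nabla h,\nabla\eta}+j\int\eta\Theta^2S_j\leq CR^{n-j}.
\]
Since $1\leq|\nabla h|^2+\Theta$, this and \eqref{Ij} prove \eqref{Sj}.
\end{proof}

\begin{corollary}\label{rank}
Let $n\geq2$, and let $v\in C^{2,1}_{\rm loc}(\R^n)$ have $(n-1)$-admissible graph with constant $H_{n-1}$. Then $H_{n-1}=H_n=0$.
\end{corollary}

\begin{proof}
By \eqref{Ij} we have $S_{n-1}R^n\leq CR$, so $S_{n-1}=0$. (For the mean and the scalar curvature this step goes back to Chern \cite{Ch2}.) The proofs of Lemma \ref{basic}(i),(iii) are valid in the present regularity. So the graph is stable. By \eqref{Sj} with $j=n-2$, the function $r=|X|$ satisfies the hypothesis of (iii). Hence $V_{n-1}=-nS_n$ vanishes.
\end{proof}

\begin{theorem}\label{bernn}
Let $n\geq2$, and let $\Sigma\subset\R^{n+1}$ be the graph of a smooth function $v$ on $\R^n$. Assume that $H_{n-1}$ is constant and that $H_1,\dots,H_{n-1}\geq0$ for the downward normal. Then $H_{n-1}=0$ and, after a rotation of $\R^n$,
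\[
v(x)=v_0(x_1,\dots,x_{n-2})+\alpha x_{n-1}+\alpha'x_n
\]
with $v_0$ convex and $\alpha,\alpha'\in\R$. Conversely, every smooth function of this form satisfies the hypotheses.
\end{theorem}

\begin{proof}
By Corollary \ref{rank}, $0$ is a double root of the characteristic polynomial of $A$. As all the $S_j$ are non-negative, $\det(A+\lambda I)>0$ for $\lambda>0$. So $A\geq0$ and $v$ is convex. By Hartman's theorem \cite{Ha}, a complete hypersurface with non-negative sectional curvature and $\dim\ker A\geq2$ everywhere is invariant under the translations of a $2$-plane. This gives the form of $v$. The converse is clear.
\end{proof}

For $n=2$ this is Bernstein's theorem.

\section{Further results for entire graphs with constant scalar curvature}

When the scalar curvature vanishes, the mean curvature may change sign, as it does for $v=\sin x_1$. We now remove the admissibility assumption in this case. The use of Sard's theorem on the set of flat points goes back to Sacksteder \cite{Sa}; see also Huang and Wu \cite{HW}.

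\begin{theorem}\label{bern4}
Let $v$ be a smooth function on $\R^3$ whose graph has constant non-negative scalar curvature. Then the graph is flat and, after a rotation of $\R^3$,
\[
v(x)=v_0(x_1)+\alpha x_2+\alpha'x_3 .
\]
\end{theorem}

\begin{proof}
We have $S_1^2=|A|^2+2S_2$. If $S_2>0$, then $S_1$ never vanishes, and Corollary \ref{rank} applied to $v$ or $-v$ gives a contradiction. So $S_2=0$, and the zero set of $S_1$ is $\mathcal Z=\{D^2v=0\}$. Let $U$ be a component of $\R^3\setminus\mathcal Z$. We show that $S_3=0$ on $U$. Changing the sign of $v$ if necessary, we may assume that $S_1>0$ on $U$.

The map $\ell=(Dv,\ v-\pair{x,Dv})$ satisfies $d\ell=0$ on $\mathcal Z$. By Sard's theorem, applied to each coordinate, $\ell$ is constant on every connected subset of $\mathcal Z$. Let $W$ be a component of $\R^3\setminus\overline U$. The closed sets $\overline W$ and $\R^3\setminus W$ are connected and cover $\R^3$. Since $\R^3$ is unicoherent, their intersection $\partial W$ is connected. As $\partial W\subset\partial U\subset\mathcal Z$, the map $\ell$ has a constant value on $\partial W$. Let $\tilde\ell$ equal $\ell$ on $\overline U$, and equal this constant on each $W$.

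Consider a segment $[x,y]$. If it misses $\overline U$, then $\tilde\ell(x)=\tilde\ell(y)$. Otherwise $\tilde\ell(x)=\ell(x')$ and $\tilde\ell(y)=\ell(y')$, where $x'$ and $y'$ are its first and last points in $\overline U$. In both cases
\[
|\tilde\ell(x)-\tilde\ell(y)|\leq|x-y|\max_{[x,y]}|d\ell| .
\]
Hence $\tilde\ell$ is differentiable, with zero differential, at the points of $\partial U$. So $d\tilde\ell$ equals $d\ell$ on $U$ and $0$ elsewhere, and it is locally Lipschitz.

Write $\tilde\ell=(p,q)$ and $\tilde v=\pair{p,x}+q$. Since $\pair{x,dp}+dq=0$, we have $D\tilde v=p$. Thus $\tilde v\in C^{2,1}_{\rm loc}(\R^3)$ coincides with $v$ on $U$ and has zero Hessian elsewhere. Its graph has $S_1\geq0$ and $S_2=0$. By Corollary \ref{rank}, $S_3=0$ on $U$.

Therefore $S_2=S_3=0$ on the whole graph of $v$. So $A$ has rank at most one and the graph is flat. The conclusion follows from \cite{HN}.
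\end{proof}

\end{document}
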